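\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}

\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\JJ}{\mathcal J}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\pg}{\widetilde p_g}
\newcommand{\hmu}{\widehat\mu}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
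\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Jac}{Jac}
\numberwithin{equation}{section}

\begin{document}
\title[The sharp second-order bound for the spectral genus]{The sharp second-order bound for the spectral genus of an isolated hypersurface singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eriksson and Freixas i Montplet conjectured that the spectral genus and the Milnor number of an $n$-dimensional isolated hypersurface singularity satisfy $(n+2)!\,\pg\leq\mu-1$. We determine how large the difference between $\mu$ and $(n+2)!\,\pg$ must be. For arbitrary isolated hypersurface singularities of a fixed dimension $n\geq1$, we prove that
\[
(n+2)!\,\pg\leq\mu-\left(\binom{n+1}{2}-o(1)\right)\mu^{n/(n+1)}\quad\text{as}\quad\mu\to\infty.
\]
Both the exponent and the constant are optimal. We also prove an explicit inequality with the same exponent, valid for every $\mu$. It contains the conjectured inequality, in which equality holds only for ordinary double points and the plane cusp. As an application, we bound the rate of degeneration of the holomorphic analytic torsion.
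\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} Let $f\colon(\CC^{n+1},0)\to(\CC,0)$, with $n\geq1$, define an isolated singularity of multiplicity $d\geq2$ and Milnor number $\mu$. Let $\alpha_1\leq\dots\leq\alpha_\mu$ be its spectral numbers, normalized to lie in $(0,n+1)$. The \emph{spectral genus} of Eriksson and Freixas i Montplet \cite{EF} and the quantity we shall call the \emph{defect} are
\[
\pg=\sum_{\alpha_i<1}(1-\alpha_i),\qquad D=\mu-(n+2)!\,\pg .
\]
The conjecture of \cite{EF}, an analogue of Durfee's conjecture on the geometric genus, asserts that $D>0$ (weak form), and even that $D\geq1$ (strong form). Theorem A of that paper proves the strong form for homogeneous singularities, for quasi-homogeneous or irreducible curves, and for large dilates of a fixed convenient non-degenerate singularity. Theorem B there gives the weak form for curves and for quasi-homogeneous singularities; see \cite{EF2} for another approach to the latter.

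More recently, Liu, Yau and Zhang \cite{LYZ} proved the generalized Yau conjecture, a refinement of the Durfee inequality, in four or more variables. Their introduction also reviews recent work of Du, J.~Liu and Tang on that inequality. By suspension they obtain the weak form for all $n\geq2$ \cite[Corollary 3]{LYZ}. The resulting lower bound for $D$ has the order of a monodromy operator in its denominator.

\subsection{} For a homogeneous singularity, one has $\mu=(d-1)^{n+1}$ and $(n+2)!\,\pg=(d-1)(d-2)\cdots(d-n-1)$, by \cite[Section 4]{EF}. Therefore
\begin{equation}\label{eq:homogeneous}
D=\binom{n+1}{2}\mu^{n/(n+1)}+O\big(\mu^{(n-1)/(n+1)}\big).
\end{equation}
Our main result is that, asymptotically, no singularity has a smaller defect.

\begin{theoremA}
For every $n\geq1$ and $\varepsilon>0$ there exists $\mu_0$ such that every $n$-dimensional isolated hypersurface singularity with $\mu\geq\mu_0$ satisfies
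\[
(n+2)!\,\pg\leq\mu-\left(\binom{n+1}{2}-\varepsilon\right)\mu^{n/(n+1)}.
\]
The constant $\binom{n+1}{2}$ is optimal. Along any sequence of singularities with $\mu\to\infty$ and $D\sim\binom{n+1}{2}\mu^{n/(n+1)}$, the multiplicity satisfies $d\sim\mu^{1/(n+1)}$.
\end{theoremA}

A defect of order $\mu^{n/(n+1)}$ was found for the dilates of a fixed Newton polyhedron in \cite[Section 6]{EF}; Kerner and N\'emethi \cite{KN} had studied the geometric genus in the same setting. Theorem A makes no non-degeneracy assumption and is uniform in the singularity. It follows from Theorem \ref{thm:lct}, where the lower bound is expressed through the log canonical threshold of the Jacobian ideal.

\subsection{} Our proof does not provide a value for $\mu_0$. The second result holds for all Milnor numbers and still has the optimal exponent.

\begin{theoremB}
Every isolated hypersurface singularity of dimension $n\geq1$ satisfies
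\[
(n+2)!\,\pg\leq\mu-\max\left\{1,\ \tfrac16\,\mu^{n/(n+1)}\right\}.
\]
One has $D=1$ exactly for ordinary double points and for the plane cusp $x^2+y^3$. For $n=1$, one has moreover
\[
6\,\pg<\mu-\sqrt\mu+1 .
\]
\end{theoremB}

An ordinary multiple point of a plane curve has $6\pg=\mu-\sqrt\mu$, so the last bound is optimal up to an additive constant. For $n\geq2$, we do not know whether the error term in Theorem A can be taken as small as in \eqref{eq:homogeneous}.

\subsection{} Consider a projective degeneration $\mathcal X\to\Delta$ of relative dimension $n$, with smooth total space carrying a K\"ahler form which is rational on the smooth fibers. Suppose that $\mathcal X_0$ has isolated singularities, with Milnor numbers $\mu_j$ and defects $D_j$. By \cite[Section 3]{EF}, the analytic torsion satisfies
\[
(-1)^n\log\tau(\mathcal X_t,\OO_{\mathcal X_t})=\frac{\sum_jD_j}{(n+2)!}\log|t|^2+O(\log\log|t|^{-1}).
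\]
For curves, $\tau^{-1}$ is a constant multiple of the determinant of the Laplace--Beltrami operator. Theorem B thus gives the following strengthening of \cite[Theorem C]{EF}.

\begin{corollaryC}
For every $\varepsilon>0$, as $t\to0$,
\[
\tau(\mathcal X_t,\OO_{\mathcal X_t})^{(-1)^n}=O(|t|^{c-\varepsilon}),\qquad c=\frac{2}{(n+2)!}\sum_j\max\left\{1,\ \tfrac16\,\mu_j^{n/(n+1)}\right\}.
\]
If $n=1$, then $\det\Delta_{\mathcal X_t}=O(|t|^{c'-\varepsilon})$, with $c'=\frac13\sum_j\max\{1,\sqrt{\mu_j}-1\}$.
\end{corollaryC}

\subsection{} The proofs use reduction modulo $p$ and differential operators of order less than $p$ applied to powers of $f$. Ideals generated by derivatives of powers of $f$ are familiar from the theory of test ideals \cite{BMS}. Logarithmic operators of order less than $p$ are the main tool of \cite{LYZ}, and the argument of Du described in \cite[\textsection1.2]{LYZ} compares a polar intersection number with a count of Frobenius coefficients. Those arguments count on the first blowup.

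Here we attach a divisorial valuation to each spectral number less than one, and extract from it a gain proportional to its log discrepancy. This yields Theorem B for $n\geq2$; curves are handled by a direct computation. It also shows that, if the defect is small, then most of these valuations have small log discrepancy. Approximation by multiplier ideals, in the manner of Demailly and of \cite{ELS}, then produces a birational model of bounded complexity which detects them. Repeating the count with the logarithmic vector fields of this model gives the sharp constant.

\section{Spectral numbers and valuations}

In this section, we fix notation and attach valuations and weights to the small spectral numbers.

\subsection{}\label{subsec:notation} Put $N=n+1$. By finite determinacy, we may assume that $f$ is a polynomial in $x_1,\dots,x_N$. Let $(\OO,\mm)$ be the local ring of $\Aff^N$ at the origin, $\KK$ its fraction field, and $J=(\partial_1f,\dots,\partial_Nf)$. For $\mm$-primary ideals, $\ell(\fa)$ denotes the colength, $e(\fa)$ the multiplicity, and $e(\fa;h)$ the multiplicity of $\fa$ in $\OO/(h)$. The mixed multiplicity of $j$ copies of $\fa$ and $N-j$ copies of $\fb$ is $e_j(\fa,\fb)$.

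We use the following standard facts; see \cite{HS}. In a Cohen--Macaulay local ring, the colength is at most the multiplicity. One has $e(\fa;hh')=e(\fa;h)+e(\fa;h')$, and $e_1(\fa,\fb)=e(\fb;h)$ for general $h\in\fa$. The inequalities of Lech \cite{Lech} and Teissier read
\begin{equation}\label{eq:LT}
e(\fa)\leq N!\,\ell(\fa),\qquad e_j(\fa,\fb)^N\leq e(\fa)^je(\fb)^{N-j}.
\end{equation}
Finally, by \cite{Teissier}, in general linear coordinates we have
\begin{equation}\label{eq:polar}
\hmu:=\ell\big((f,\partial_2f,\dots,\partial_Nf)\big)=\mu+\mu',\qquad\mu'=e_1(\mm,J)\leq\mu^{1-1/N}.
\end{equation}

\subsection{} Fix a log resolution of the germ $f$ which is an isomorphism outside the origin. Let $\Sigma$ be the set of valuations of its exceptional divisors, rescaled so that $v(f)=1$. Let $A(v)$ be the log discrepancy of $v$ over $\Aff^N$, rescaled in the same way. For $0<t<1$, the multiplier ideal of $f^t$ is
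\[
\JJ(f^t)=\{g\in\OO: v(g)+A(v)>t\ \text{ for all }v\in\Sigma\}.
\]
By the theorem of Varchenko and Budur \cite{Budur}, its colength is the number of spectral numbers $\alpha_i\leq t$. From now on, $i$ ranges over the indices $1,\dots,r$ with $\alpha_i<1$. We put $s_i=1-\alpha_i$, so that $\pg=\sum s_i$.

\begin{lemma}\label{lem:states}
There are $v_1,\dots,v_r\in\Sigma$ such that the numbers $\gamma_i=\alpha_i-A(v_i)$ are non-negative and, for every $S\subseteq\{1,\dots,r\}$, the ideal
\[
\fa_S=\{g\in\OO: v_i(g)>\gamma_i\ \text{ for all }i\in S\}
\]
has colength at least $\#S$.
\end{lemma}

\begin{proof}
At a jumping number $\alpha$, the conditions $v(g)+A(v)\geq\alpha$ are replaced by strict inequalities. Make these replacements one valuation at a time, and refine the result to a chain of ideals $\OO=I_0\supset I_1\supset\dots\supset I_r$ with quotients of length one. The $i$-th step occurs at $\alpha_i$; let $v_i$ be the valuation responsible for it. Then $v_i(I_{i-1})\geq\gamma_i$, and every $g\in I_{i-1}$ with $v_i(g)>\gamma_i$ lies in $I_i$. An element of $I_{i-1}\setminus I_i$ thus has value $\gamma_i$, so $\gamma_i\geq0$. For $i\in S$, the image of $\fa_S\cap I_{i-1}$ in $I_{i-1}/I_i$ is zero, which gives the bound.
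\end{proof}

We fix such a choice and write $A_i=A(v_i)$.

\subsection{}\label{subsec:weights} Let $v\in\Sigma$. For a derivation $\xi$ of $\KK$, set $v(\xi)=\inf_{g\neq0}(v(\xi g)-v(g))$. Choose coordinates $z_1,\dots,z_N$ near the generic point of the divisor of $v$, such that this divisor is $z_1=0$. The derivations with $v(\xi)\geq0$ form a lattice over the valuation ring, with basis $z_1\partial_{z_1},\partial_{z_2},\dots,\partial_{z_N}$.

Let $y_1,\dots,y_N\in\KK$ satisfy $dy_1\wedge\dots\wedge dy_N\neq0$. By row reduction, the lattice has a basis $h_1\xi_1,\dots,h_N\xi_N$, with $h_j\in\KK$ and
\[
\xi_j=\partial_{y_j}+\sum_{l>j}c_{jl}\,\partial_{y_l},\qquad c_{jl}\in\KK.
\]
We call $w_j=v(h_j)=-v(\xi_j)$ the \emph{weights} of $v$ with respect to $y$. Taking determinants gives
\begin{equation}\label{eq:sum-weights}
w_1+\dots+w_N=v\big(z_1\det(\partial y/\partial z)\big)=A(v)-v\big(\det(\partial x/\partial y)\big).
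\end{equation}
Order the monomials $y^m$ lexicographically, comparing $m_N$ first. Let $F$ be a polynomial in $y$ whose coefficients are killed by all derivations, with leading term $cy^m$. Since $\xi_j$ acts as $\partial_{y_j}$ on polynomials in $y_1,\dots,y_j$, we have $\xi_1^{m_1}\cdots\xi_N^{m_N}F=m!\,c$. Hence
\begin{equation}\label{eq:leading}
v(c)\geq v(F)-m\cdot w .
\end{equation}
This discussion is also valid in characteristic $p$, provided that all $m_j<p$.

Unless otherwise stated, weights are taken with respect to $x$. Then $\sum w_j=A(v)$, and $w_j\geq v(x_j)>0$ because $\xi_jx_j=1$. Applying the two bases of the lattice to $x_1$, we see that $w_1=v(x_1)$, since $v(z_1\partial_{z_1}x_1)=v(x_1)$ in characteristic zero. We choose the linear coordinates $x$ to be general. Then \eqref{eq:polar} holds, and $\partial_N$ minimizes each $v\in\Sigma$ among constant vector fields. Thus
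\begin{equation}\label{eq:derivative}
v(\partial_j)\geq-w_N\ \text{ for all }j,\qquad v(J)\geq1-w_N\geq1-A(v).
\end{equation}
For $v=v_i$, note that $w_N<A_i\leq\alpha_i<1$.

\begin{lemma}\label{lem:volume}
The weights of each $v_i$ satisfy $\hmu\,w_1\cdots w_N\geq(1-w_N)^{N-1}$.
\end{lemma}

\begin{proof}
Let $\fa$ be $\mm$-primary. By \eqref{eq:leading}, the monomials $x^m$ with $m\cdot w<j\,v_i(\fa)$ are linearly independent modulo $\fa^j$. Letting $j\to\infty$ gives $e(\fa)\,w_1\cdots w_N\geq v_i(\fa)^N$. Choose positive integers $a,b$ with $a/b=1-w_N$, and take $\fa=(f^a,(\partial_2f)^b,\dots,(\partial_Nf)^b)$. Then $e(\fa)=ab^{N-1}\hmu$ and $v_i(\fa)=a$.
\end{proof}

\section{Counting in positive characteristic}

In this section, we turn Lemma \ref{lem:states} into lower bounds for colengths in characteristic $p$.

\subsection{} In each application, the singularity and finitely many auxiliary ideals, derivations and birational models are fixed. We spread them out over a finitely generated subring of $\CC$ and pass to geometric closed fibers, of characteristic $p\to\infty$, keeping the same notation.

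After localizing the subring, the models remain smooth and their boundaries have simple normal crossings. The log discrepancies, the weights, the values of the $v_i$ on the fixed data, and the colengths of the fixed ideals are unchanged. The finitely many ideals $\fa_S$ are direct images of line bundles on the resolution, so we may assume that they commute with base change. Hence Lemma \ref{lem:states} remains true. For two fixed $\mm$-primary ideals, all the colengths $\ell(\fa^j\fb^l)$ are preserved simultaneously. This follows from generic flatness for the finitely generated algebras $\bigoplus_{j,l}\fa^j\fb^l/\fa^{j+1}\fb^l$ and $\bigoplus_l\fb^l/\fb^{l+1}$.

\subsection{} Put $k=p-1$, and let $m$ range over $\{0,\dots,k\}^N$. Every $F\in\KK$ is uniquely a sum $\sum c_m^px^m$, and $F\in\OO$ if and only if all $c_m\in\OO$. Leading terms refer to this expansion and to the order of \textsection\ref{subsec:weights}.

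\begin{lemma}\label{lem:count}
Let $W\subseteq\OO$ be an ideal in characteristic $p$. Let $\mathcal S$ be a set of pairs $(i,m)$ such that $v_i(c)>\gamma_i$ whenever $(i,m)\in\mathcal S$ and $c^px^m$ is the leading term of an element of $W$. Then $\ell(W)\geq\#\mathcal S$.
\end{lemma}

\begin{proof}
The elements $c$ such that $c^px^m$ is a leading term of $W$ form, together with $0$, an ideal $W^{(m)}$. Filtering $\OO$ by the leading exponent gives $\ell(W)=\sum_m\ell(W^{(m)})$, since the ground field is perfect. Apply Lemma \ref{lem:states} to each $W^{(m)}$.
\end{proof}

\begin{corollary}\label{cor:ideals}
Let $\fa\subseteq\OO$ be an ideal of finite colength in characteristic zero, and let $t>0$. Then $\#\{i:\alpha_i<t\,v_i(\fa)\}\leq t^N\ell(\fa)$.
\end{corollary}

\begin{proof}
We may assume $\fa\neq\OO$. Take $W=\fa^{\lceil tp\rceil}$. By \eqref{eq:leading}, a leading term $c^px^m$ of $W$ has $v_i(c)\geq t\,v_i(\fa)-A_i$. This exceeds $\gamma_i$ for the indices under consideration, whatever $m$ is. So their number is at most $\ell(W)/p^N$, which tends to $t^Ne(\fa)/N!$. We conclude by \eqref{eq:LT}.
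\end{proof}

\subsection{} In characteristic $p$, a \emph{$v$-norm} is a function $\nu\colon\KK\to\mathbb R\cup\{\infty\}$ with $\nu(F+G)\geq\min\{\nu(F),\nu(G)\}$ and $\nu(c^pF)=pv(c)+\nu(F)$. Let $\nu_m$ be the supremum of $\nu$ on the elements with leading term $x^m$. If $F$ has leading term $c^px^m$, then
\begin{equation}\label{eq:norm-leading}
pv(c)\geq\nu(F)-\nu_m .
\end{equation}
For a Cartier divisor on a proper birational model of $\Aff^N$, its value under $v$ is the value of a local equation at the center of $v$.

\begin{lemma}\label{lem:norm}
Let $Y\to\Aff^N$ be proper and birational, with $Y$ smooth and relative canonical divisor $K_Y$. Let $E$ be a reduced simple normal crossings divisor on $Y$. Let $v\in\Sigma$, let $P$ be a closed point of its center on $Y$, and put $A=A(v)$ and $B=v(K_Y+E)$. There is a $v$-norm $\nu$ with the following properties.
\begin{enumerate}
\item Neither multiplication by elements of $\OO_{Y,P}$ nor the action of $T_Y(-\log E)_P$ decreases $\nu$. Multiplication by a local equation of a divisor $L$ supported on $E$ adds $v(L)$ to $\nu$.
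\item $\nu(F)\geq v(F)-k(A-B)$ for all $F$. In particular, $\nu_m\geq-k(A-B)$.
\item $\sum_m\nu_m\leq p^NkB/2$.
\end{enumerate}
If $Y=\Aff^N$ and $E=\{x_1=0\}$, then $B=w_1$, and one can take $\nu$ with $\nu_m=m_1w_1$.
\end{lemma}

\begin{proof}
Choose local coordinates $y$ at $P$ with $E=\{y_1\cdots y_b=0\}$, and put $\Jac=\det(\partial x/\partial y)$. Then $B=v(\Jac)+\sum_{j\leq b}v(y_j)$. Define
\[
\nu\Big(\sum_mc_m^py^m\Big)=\min_m\Big(pv(c_m)+\sum_{j\leq b}m_jv(y_j)\Big).
\]
For $j\leq b$, multiplication by $y_j$ adds $v(y_j)$ to $\nu$, and $y_j\partial_{y_j}$ does not decrease it. For $j>b$, neither $y_j$ nor $\partial_{y_j}$ decreases it. As $\OO_{Y,P}=\bigoplus y^m\OO_{Y,P}^p$, this proves (1). The last assertion of the lemma follows on taking $y=x$.

Put $\mathbf k=(k,\dots,k)$, and let $\Phi_y(F)\in\KK^p$ be the coefficient of $y^{\mathbf k}$ in $F$. This monomial is the largest one, so \eqref{eq:sum-weights} and \eqref{eq:leading} give $v(\Phi_y(F))\geq v(F)-k(A-v(\Jac))$. Since $c_m^p=\Phi_y(y^{\mathbf k-m}F)$ and all $v(y_j)\geq0$, we obtain
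\[
pv(c_m)\geq v(F)+\sum_{j\leq b}(k-m_j)v(y_j)-k(A-v(\Jac)).
\]
This is (2).

The Cartier operator $F\,dy_1\wedge\dots\wedge dy_N\mapsto\Phi_y(F)^{1/p}\,dy_1\wedge\dots\wedge dy_N$ is independent of the coordinates \cite[\textsection1.3]{BK}. This means that $\Phi_x(F)=\Phi_y(\Jac^{-k}F)$. Consider the $\KK^p$-bilinear form $(F,G)\mapsto\Phi_x(FG)$. In the basis $(x^m)$, its matrix is a permutation matrix. In the basis $(y^m)$, its determinant is, up to sign, the norm of $\Jac^{-k}$ from $\KK$ to $\KK^p$, which is $\Jac^{-kp^N}$. Hence the matrix $T$ expressing $(x^m)$ in the basis $(y^m)$ has $v(\det T)=p^Nk\,v(\Jac)/2$.

For each $m$, take any $F_m$ with leading term $x^m$. The matrix of $(F_m)$ in the basis $(y^m)$ also has determinant $\det T$, and its $(m,m')$ entry has value at least $\nu(F_m)-\nu(y^{m'})$. Expanding the determinant, we find
\[
\sum_m\nu(F_m)\leq v(\det T)+\sum_m\nu(y^m)=p^NkB/2 .
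\]
This proves (3).
\end{proof}

\section{Explicit bounds}

In this section, we prove Theorem B. The first proposition will also be needed for Theorem A.

\subsection{} For each $i$, with $w_1,\dots,w_N$ the weights of $v_i$, define
\[
g_i=w_1+\frac{s_i(w_2+\dots+w_{N-1})+s_i^2w_N}{1-w_N}.
\]
We have
\begin{equation}\label{eq:gain}
g_i\geq s_i^2A_i,\qquad g_i\geq Ns_i\,\hmu^{-1/N}.
\end{equation}
The first inequality is clear. The second follows from Lemma \ref{lem:volume} and the inequality of arithmetic and geometric means, applied to the $N$ terms of $g_i$.

\begin{proposition}\label{prop:first}
For $0<t\leq1$, we have $\#\{i:\alpha_i<t\}\leq\hmu\,t^N/N!$. Moreover,
\begin{equation}\label{eq:first}
\pg+\frac12\sum_ig_i\leq\frac{\hmu}{(N+1)!}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $0<t<1$, and put $a=\lceil tp\rceil$, so that $a<p$ for large $p$. Let $W$ be the ideal generated by the derivatives of $f^a$ of order at most $a$ with respect to $x_2,\dots,x_N$. For $j\leq a$,
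\[
\partial_{l_1}\cdots\partial_{l_j}f^a\equiv\frac{a!}{(a-j)!}\,f^{a-j}(\partial_{l_1}f)\cdots(\partial_{l_j}f)\pmod{f^{a-j+1}}.
\]
So the image of $W\cap(f^{a-j})$ in $(f^{a-j})/(f^{a-j+1})\simeq\OO/(f)$ contains the $j$-th power of the parameter ideal $(\partial_2f,\dots,\partial_Nf)$. As $f^a\in W$, we get
\[
\ell(W)\leq\hmu\sum_{j=1}^a\binom{j+N-2}{N-1}=\hmu\binom{a+N-1}{N}.
\]

Let $c^px^m$ be a leading term of $W$, and fix $i$. There are two lower bounds:
\[
pv_i(c)\geq a-k(A_i-w_1)-m_1w_1,\qquad pv_i(c)\geq a(1-w_N)-m\cdot w .
\]
The first comes from \eqref{eq:norm-leading} and Lemma \ref{lem:norm} with $E=\{x_1=0\}$, for which $\partial_2,\dots,\partial_N$ are logarithmic. The second comes from \eqref{eq:leading} and \eqref{eq:derivative}. With $u_j=1-m_j/p$, it follows that $v_i(c)>\gamma_i$ as soon as $t>\tau_i(u)$, where
\[
\tau_i(u)=\min\Big\{\alpha_i-u_1w_1,\ \frac{\alpha_i-u\cdot w}{1-w_N}\Big\}.
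\]
Apply Lemma \ref{lem:count}, divide by $p^N$ and let $p\to\infty$. We obtain
\[
\sum_i\vol\{u\in[0,1]^N:\tau_i(u)<t\}\leq\hmu\,t^N/N!.
\]
Since $0\leq\tau_i\leq\alpha_i$, the first assertion follows, the case $t=1$ by a limit. Integration over $t$ gives
\[
\pg+\sum_i\int_{[0,1]^N}(\alpha_i-\tau_i(u))\,du\leq\frac{\hmu}{(N+1)!}.
\]
Bound $\tau_i$ by its first entry where $u_N\leq\alpha_i$, and by its second entry where $u_N>\alpha_i$. The $i$-th integral is then at least
\[
\frac{\alpha_iw_1}{2}+\frac{s_i(w_1+\dots+w_{N-1})+s_i^2w_N}{2(1-w_N)}\geq\frac{g_i}{2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem B for $n\geq2$} If $\pg=0$, then $D=\mu$ and the assertions are clear. Suppose that $\pg>0$. By \eqref{eq:gain} and \eqref{eq:first},
\begin{equation}\label{eq:psi}
(N+1)!\,\pg\leq\Psi(\hmu),\qquad\Psi(y)=\frac{y}{1+\frac N2y^{-1/N}},
\end{equation}
and $\Psi$ is increasing.

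We claim that $b=\mu^{1/N}$ is at least $2$. For $N\geq4$, Proposition \ref{prop:first} gives $3\cdot2^{N-1}\leq N!\leq\hmu\leq b^N+b^{N-1}$, which suffices. For $N=3$, a singularity with $\mu\leq8$ is simple or of type $\widetilde E_6$ \cite{AGV}, and has $\pg=0$. So in this case $\mu\geq9$.

Now $b^N+b^{N-1}\leq(b+1/N)^N$, and
\[
\frac{N}{2(b+1/N)}\geq\frac{N^2}{(2N+1)b}\geq\frac{9}{7b}.
\]
Hence \eqref{eq:polar} and \eqref{eq:psi} give
\[
D\geq b^N-\frac{b^N+b^{N-1}}{1+9/(7b)}=\frac{2b}{7b+9}\,b^{N-1}\geq\frac4{23}\,\mu^{n/(n+1)}.
\]
The right hand side exceeds $\mu^{n/(n+1)}/6$. It also exceeds $1$, except when $N=3$ and $\mu=9,10,11,12,13$. In these cases \eqref{eq:polar} gives $\hmu\leq13,14,15,17,18$, respectively. The corresponding values of $\Psi$ are less than $7.94$, $8.63$, $9.33$, $10.74$, $11.45$, so again $D>1$. \qed

\subsection{Plane curves} Let $n=1$. Let $P$ range over the points blown up in the minimal embedded resolution, including the origin in all cases. Write $m_P$ for the multiplicity of the strict transform at $P$, $E_P$ for the exceptional curve of $P$ on the resolution, $E_P^*$ for its total transform, and $a_P=\ord_{E_P}f$. Let $\pi_P\in\{0,1,2\}$ be the number of exceptional curves through $P$. Finally, put
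\[
\beta=\sum\frac{\gcd(a,a')^2}{aa'}>0,
\]
where the sum is over the nodes of the total transform of $f=0$, and $a,a'$ are the multiplicities of the two branches at the node. The next identity is a local counterpart of the formulas for the tame base change conductor in \cite{EHN}.

\begin{lemma}\label{lem:curves}
We have $2D=\sum_{\pi_P\leq1}(m_P-1)+d-2+\beta$.
\end{lemma}

\begin{proof}
For $0<t<1$, write $Z_t=\sum\lfloor ta_P\rfloor E_P=\sum z_P(t)E_P^*$. The relative canonical divisor is $K=\sum E_P^*$. By local vanishing and Riemann--Roch,
\[
\ell(\JJ(f^t))=-\tfrac12Z_t\cdot(Z_t-K)=\tfrac12\sum_Pz_P(t)(z_P(t)-1),
\]
and $\pg$ is the integral of this over $(0,1)$. The mean of $z_P$ is $(m_P+\pi_P-1)/2$. With $\psi(t)=t-\lfloor t\rfloor-\frac12$, the difference between $Z_t$ and its mean is
\[
V_t=\psi(t)\sum a_PE_P-\sum\psi(a_Pt)E_P .
\]
The divisor $\sum a_PE_P$ has square $-\sum m_P^2$, and its intersection with $E_P$ is minus the number of branches meeting $E_P$. Also, $-\sum E_P^2=\sum(1+\pi_P)$. The classical identity $\int_0^1\psi(at)\psi(a't)\,dt=\gcd(a,a')^2/(12aa')$ therefore gives
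\[
-12\int_0^1V_t^2\,dt=\sum_P(m_P^2+1+\pi_P)-2\beta .
\]
Adding the contribution of the means, we find
\[
24\,\pg=\sum_P\big(4m_P^2+6m_P\pi_P-12m_P+3\pi_P^2-11\pi_P+10\big)-2\beta .
\]
Let $\rho$ be the number of branches and $\phi$ the number of points with $\pi_P\leq1$. The proximity equalities give $\sum m_P\pi_P=\sum m_P-\rho$, or equivalently $\sum_{\pi_P=2}m_P=d-\rho$. Milnor's formula reads $\mu=\sum m_P(m_P-1)-\rho+1$. Substitution yields $2D=\sum m_P+\rho-2-\phi+\beta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem B for $n=1$]
Call a point a satellite if it lies on two exceptional curves. Suppose that the strict transform has multiplicity $m$ at a satellite, and local intersection numbers $I,I'$ with these two curves. The sum of the squared multiplicities, over this point and the points reached from it through satellites only, is at most $II'$. Indeed, after blowing up, the two new crossings have intersection numbers at most $(I-m,m)$ and $(m,I'-m)$. The claim follows by induction from
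\[
m^2+m(I-m)+m(I'-m)=II'-(I-m)(I'-m)\leq II'.
\]
The sum of the multiplicities over the same points is at least $I$, since the strict transform must be separated from the first curve.

Fix $P$ with $\pi_P=1$, and consider the satellites $Q$ whose last non-satellite predecessor is $P$. If there are any, the first is the crossing of the earlier curve through $P$ with the exceptional curve of $P$. There, $I\leq d-m_P$ and $I'\leq m_P$. Hence
\[
m_P(m_P-1)+\sum_Qm_Q(m_Q-1)\leq m_P(m_P-1)+(d-m_P)(m_P-1)=d(m_P-1).
\]
Summing, and adding the origin, we get $\mu\leq d\sum_{\pi_P\leq1}(m_P-1)$. By Lemma \ref{lem:curves},
\[
2D>\mu/d+d-2\geq2\sqrt\mu-2 .
\]
For $\mu\geq4$, this gives $D>\max\{1,\sqrt\mu/2\}$. The remaining singularities are of types $A_1,A_2,A_3$, with $D=1,1,3/2$.
\end{proof}

\subsection{} We record a consequence in terms of the log canonical threshold. Recall that $A_i\geq\lct(f)\geq1/d$; see \cite[Chapter 9]{Laz}.

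\begin{corollary}\label{cor:multiplicity}
Every isolated hypersurface singularity of dimension $n\geq1$ satisfies
\[
D\geq\frac{\mu\,\lct(f)}{112(n+2)}\geq\frac{\mu}{112(n+2)\,d}.
\]
\end{corollary}

\begin{proof}
We may assume $D\leq\mu/2$, so that $\pg\geq\mu/(2(N+1)!)$. Since $r\leq2\mu/N!$, we have $\sum s_i^2\geq\pg^{\,2}/r\geq\mu/(8(N+1)(N+1)!)$. On the other hand, \eqref{eq:polar}, \eqref{eq:gain}, \eqref{eq:first} and Theorem B give
\begin{equation}\label{eq:tight}
\frac{(N+1)!}{2}\sum_is_i^2A_i\leq D+\mu'\leq7D .
\end{equation}
Combining the two inequalities proves the corollary.
\end{proof}

\section{Logarithmic models}

In this section, we repeat the count with the logarithmic vector fields of a birational model. Using fewer vector fields produces a larger gain, but also replaces $\mu$ by a larger multiplicity. We estimate both effects.

\subsection{} A \emph{model} consists of a projective birational morphism $Y\to\Aff^N$ and a divisor $L$, with the following properties. The variety $Y$ is smooth, the morphism is an isomorphism outside the origin, and the reduced fiber over the origin is a simple normal crossings divisor $E$. The divisor $L$ is effective, non-zero and supported on $E$. The sheaves $\OO_Y(-L)$ and $T_Y(-\log E)(-L)$ are globally generated.

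The sections of these two sheaves, localized at the origin, form an ideal $\fh\subset\OO$ and a submodule $\Xi\subset\Der(\OO)$. We say that the model has \emph{size at most $M$} if
\[
\mm^M\subseteq\fh,\qquad\mm^M\Der(\OO)\subseteq\Xi .
\]

\begin{lemma}\label{lem:bounded}
For every integer $\Lambda\geq1$ there is an $M=M(N,\Lambda)$ such that every ideal of $\OO$ of colength at most $\Lambda$ becomes invertible on a model of size at most $M$.
\end{lemma}

\begin{proof}
These ideals contain $\mm^\Lambda$, so they are parametrized by a closed subset of a finite union of Grassmannians. Let $S$ be an irreducible closed subvariety of it. Over the function field of $S$, take a log resolution of the product of $\mm$ and the universal ideal, by blowing up smooth centers over the origin. There is an effective exceptional divisor whose negative is relatively ample. For a large multiple $L$ of it, both sheaves are globally generated. Since $\fh$ and $\Xi$ have finite colength, the two inclusions hold for some $M$. The resolution, finitely many generating sections and the two inclusions extend over a dense open subset of $S$, where they give models of size at most $M$. We conclude by noetherian induction.
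\end{proof}

\subsection{} For the rest of this section, fix a model of size at most $M$, and put
\[
I=\{\xi f:\xi\in\Xi\},\qquad L_i=v_i(L)=v_i(\fh),\qquad B_i=v_i(K_Y+E).
\]
Then $\mm^MJ\subseteq I\subseteq J$ and $L_i\leq Mv_i(\mm)\leq M/d$. Also $0\leq B_i\leq A_i$, since $(Y,E)$ is log canonical.

\begin{proposition}\label{prop:log}
We have
\[
\pg+\sum_i\Big(L_i+\frac{B_i}2\Big)\leq\frac1{(N+1)!}\sum_{j=0}^Ne_j(\fh,I)+(M+1)M^N .
\]
\end{proposition}

\begin{proof}
In characteristic $p$, consider the operators
\[
Q=h\,\xi_1\cdots\xi_j,\qquad0\leq j\leq k,\quad h\in\fh^{k-j},\quad\xi_1,\dots,\xi_j\in\Xi .
\]
For $0\leq a\leq k$, let $W_a$ be the ideal generated by all the $Qf^a$. We estimate $\sum_a\ell(W_a)$ from both sides.

In $\OO[\lambda]/(\lambda^p)$, the truncated exponential $\mathcal E=\sum_{a\leq k}\lambda^af^a/a!$ is a unit, and $\xi\mathcal E=\lambda(\xi f)\mathcal E$ for every derivation $\xi$ of $\OO$. The $\OO$-submodule $\mathcal E^{-1}\bigoplus_aW_a\lambda^a$ has colength $\sum_a\ell(W_a)$. It contains $\mathcal E^{-1}Q\mathcal E$, a polynomial in $\lambda$ of degree at most $j$ whose coefficient of $\lambda^j$ is $h(\xi_1f)\cdots(\xi_jf)$. Filtering by the degree in $\lambda$, we find
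\begin{equation}\label{eq:upper}
\sum_{a=0}^k\ell(W_a)\leq\sum_{j=0}^k\ell(\fh^{k-j}I^j)=\frac{p^{N+1}}{(N+1)!}\sum_{j=0}^Ne_j(\fh,I)+o(p^{N+1}).
\end{equation}
The equality follows from the definition of mixed multiplicities and from $\binom Nj\int_0^1(1-t)^jt^{N-j}dt=1/(N+1)$.

For the lower bound, discard the indices with $\gamma_i<L_i$. By Lemma \ref{lem:states} there are at most $\ell(\fh)\leq M^N$ of them, and each has $s_i+L_i+B_i/2\leq M+1$. Fix a remaining index $i$, and let $\nu$ be the $v_i$-norm of Lemma \ref{lem:norm}. Locally on $Y$, an element of $\Xi$ is an equation of $L$ times a logarithmic vector field. Therefore
\[
\nu(F)\geq a+kL_i-k(A_i-B_i)\qquad\text{for all }F\in W_a .
\]
By \eqref{eq:norm-leading}, the pair $(i,m)$ can be counted in Lemma \ref{lem:count} for $W_a$ whenever
\[
a>\tau_{i,m}:=p\gamma_i-kL_i+k(A_i-B_i)+\nu_m .
\]
Lemma \ref{lem:norm}\,(2) shows that $\tau_{i,m}\geq0$, so this happens for at least $k-\tau_{i,m}$ values of $a$. By Lemma \ref{lem:norm}\,(3), the total contribution of $i$ to $\sum_a\ell(W_a)$ is at least
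\[
p^N\Big(k-p\gamma_i+kL_i-kA_i+\frac{kB_i}2\Big)=p^{N+1}\Big(s_i+L_i+\frac{B_i}2\Big)+O(p^N).
\]
Sum over $i$, compare with \eqref{eq:upper}, and let $p\to\infty$.
\end{proof}

\subsection{} We return to characteristic zero. Choose $h\in\fh$ and $\xi_1,\dots,\xi_N\in\Xi$ to be general linear combinations of generators, and put
\[
\Theta=\det(\xi_jx_l),\qquad H=h\Theta,\qquad\eta=\frac{(N+1)M}{d-1}.
\]
Let $u$ be one of the $v_i$ or a Rees valuation of $I$. At the center of $u$ on $Y$, the section $h$ generates $\OO_Y(-L)$ and the $\xi_j$ form a basis of $T_Y(-\log E)(-L)$. So $H$ is a local equation of $(N+1)L+K_Y+E$ there. For $g\in\mm^M$, we have $g\in\fh$ and $g\partial_l\in\Xi$, and hence $H$ divides $g^{N+1}$ locally. As $I\subseteq\mm^{d-1}$ and $v_i(\mm)\leq1/d$, we obtain
\begin{equation}\label{eq:H}
u(H)\leq(N+1)M\,u(\mm)\leq\eta\,u(I),\qquad v_i(H)=(N+1)L_i+B_i\leq\eta .
\end{equation}

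\begin{lemma}\label{lem:loss}
We have $e(I)+e_1(\fh,I)\leq\mu+e(I;H)$.
\end{lemma}

\begin{proof}
The parameter ideal $\fq=(\xi_1f,\dots,\xi_Nf)$ is a reduction of $I$, and Cramer's rule gives $\Theta J\subseteq\fq$. Therefore
\[
e(I)=\ell(\fq)=\ell(\fq:\Theta)+\ell(\fq+(\Theta))\leq\mu+e(I;\Theta).
\]
Add the equality $e_1(\fh,I)=e(I;h)$.
\end{proof}

The next lemma compares $e(I;H)$ with the values of the $v_i$ on $H$.

\begin{lemma}\label{lem:equi}
For $0<\theta<1$, we have
\[
(1-\theta)^N\frac{e(I;H)}{N!}\leq\sum_iv_i(H)+\frac\eta\theta\left(\frac{e(I)}{(N+1)!}-\pg+\sum_i\min\{A_i,s_i\}\right).
\]
\end{lemma}

\begin{proof}
Put $\epsilon=\theta/\eta$ and fix $0<t<1$. For a large integer $j$, set $a=\lceil tj\rceil$, $b=\lfloor\epsilon j\rfloor$ and $\fa_j=(I^a:H^b)$. Then
\[
\ell(\fa_j)=\ell(I^a)-\ell(I^a+(H^b))=\ell(I^a)-\sum_{l=0}^{b-1}\ell\big((I^a:H^l)+(H)\big).
\]
Suppose that $t>\theta$. By \eqref{eq:H}, each ideal $(I^a:H^l)$ in this sum lies in the integral closure of $I^{a-\lceil\eta b\rceil}$. By the Brian\c con--Skoda theorem, it lies in $I^{a-\lceil\eta b\rceil-N+1}$. For $t\leq\theta$, we simply omit the sum. In both cases,
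\[
\limsup_{j\to\infty}\frac{\ell(\fa_j)}{j^N}\leq\frac{e(I)}{N!}\,t^N-\epsilon\,\frac{e(I;H)}{(N-1)!}\max\{t-\theta,0\}^{N-1}.
\]
By \eqref{eq:derivative}, $v_i(\fa_j)/j\geq t(1-A_i)-\epsilon v_i(H)\geq t-A_i-\epsilon v_i(H)$. Corollary \ref{cor:ideals}, applied to $\fa_j$ with exponent $1/j$, thus shows that the right hand side of the last display is at least
\[
\#\{i:\alpha_i+A_i+\epsilon v_i(H)<t\}.
\]
Integrating over $t$, we get
\[
\sum_i\big(s_i-\min\{A_i,s_i\}-\epsilon v_i(H)\big)\leq\frac{e(I)}{(N+1)!}-\epsilon(1-\theta)^N\frac{e(I;H)}{N!},
\]
which is the claim.
\end{proof}

\section{The sharp constant}

In this section, we choose a model adapted to the singularity and prove Theorem A.

\subsection{} The main step is the following statement.

\begin{theorem}\label{thm:lct}
Along any sequence of $n$-dimensional isolated hypersurface singularities with $\mu\to\infty$ and $D=O(\mu^{n/(n+1)})$, we have
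\[
D\geq\Big(\frac n2-o(1)\Big)\,\mu\,\lct(J).
\]
\end{theorem}

We shall use the inequality of Demailly and Pham \cite{DP}, which says that
\[
\lct(J)\geq\sum_{j=1}^N\frac{e_{j-1}(J,\mm)}{e_j(J,\mm)}.
\]
Here $e_0=1$, $e_1=d-1$ and $e_N=\mu$. Put $\delta=\mu^{-1/N}$ and $\kappa=(d-1)\delta$. The inequality of arithmetic and geometric means, applied first to the last $n$ terms, gives
\begin{equation}\label{eq:DP}
\lct(J)\geq(\kappa^{-1}+n\kappa^{1/n})\,\delta\geq N\delta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lct}]
All asymptotic notation refers to the given sequence. By assumption, $D=O(\mu\delta)$.

\emph{Step 1: consequences of a small defect.} Corollary \ref{cor:multiplicity}, Proposition \ref{prop:first} and \eqref{eq:tight} give
\begin{equation}\label{eq:apriori}
1/d=O(\delta),\qquad r=O(\mu),\qquad\sum_is_i^2A_i\leq C\mu\delta
\end{equation}
for some constant $C$. By H\"older's inequality,
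\begin{equation}\label{eq:small}
\sum_i\min\{A_i,s_i\}\leq\sum_i(s_i^2A_i)^{1/3}\leq r^{2/3}(C\mu\delta)^{1/3}=o(\mu).
\end{equation}
Fix $0<\sigma<1/2$. The function $\hmu t^N/N!-\#\{i:\alpha_i<t\}$ is non-negative on $(0,1)$, and its integral is $(D+\mu')/(N+1)!=o(\mu)$. Integrating it over $[1-2\sigma,1-\sigma]$, we deduce
\begin{equation}\label{eq:weyl}
\#\{i:s_i>\sigma\}\geq(1-2\sigma)^N\frac{\mu}{N!}-o(\mu).
\end{equation}

\emph{Step 2: choice of the model.} Put $q=\lfloor\sigma^3/\delta\rfloor$, which tends to infinity, and let $\fc=\JJ(J^{1/q})$ be the multiplier ideal of $J$ with exponent $1/q$. Subadditivity \cite[Theorem 9.5.20]{Laz} gives $J\subseteq\JJ(J)\subseteq\fc^q$. Hence $\ell(\fc)\leq\mu/q^N$, which is bounded along the sequence. By Lemma \ref{lem:bounded}, $\fc$ becomes invertible on a model of size at most $M$, where $M$ depends on $\sigma$ but not on the term of the sequence.

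The coefficient in $K_Y+E$ of a component $E'$ of $E$ is its log discrepancy. It is therefore at least $\lct(J)\ord_{E'}(J)\geq q\lct(J)\ord_{E'}(\fc)$. Since $\fc\OO_Y$ is the ideal of a divisor supported on $E$, it follows that $B_i\geq q\lct(J)\,v_i(\fc)$. By the definition of multiplier ideals and \eqref{eq:derivative}, $v_i(\fc)\geq(1-A_i)/q-A_i$. Thus
\[
B_i\geq\lct(J)\big(1-(q+1)A_i\big).
\]
Use this for $s_i>\sigma$, and $B_i\geq0$ for the other indices. By \eqref{eq:apriori}, eventually $(q+1)\sum_{s_i>\sigma}A_i\leq2C\sigma\mu$. Together with \eqref{eq:weyl}, this gives
\begin{equation}\label{eq:B}
N!\sum_iB_i\geq\big((1-2\sigma)^N-2N!\,C\sigma-o(1)\big)\,\mu\lct(J).
\end{equation}

\emph{Step 3: comparison of the two effects.} Keep $\sigma$, and hence $M$, fixed. From $\mm^MJ\subseteq I\subseteq J$, $\mm^M\subseteq\fh$ and \eqref{eq:LT}, we get
\[
\mu\leq e(I)\leq(\mu^{1/N}+M)^N,\qquad e_j(\fh,I)=O(\mu\delta^j).
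\]
With \eqref{eq:small}, this shows that the expression in parentheses on the right in Lemma \ref{lem:equi} is $o(\mu)$. By \eqref{eq:H} and \eqref{eq:apriori}, $\eta=O(\delta)$ and $\sum v_i(H)=O(\mu\delta)$. Apply Lemma \ref{lem:equi} with $\theta$ tending to zero sufficiently slowly. We obtain
\[
e(I;H)\leq N!\sum_i\big((N+1)L_i+B_i\big)+o(\mu\delta).
\]
In Proposition \ref{prop:log}, the terms with $j\geq2$ and the constant term are $o(\mu\delta)$, because $N\geq2$. Combining that proposition with Lemma \ref{lem:loss} and the last inequality gives
\[
(N+1)!\,\pg+(N+1)!\sum_i\Big(L_i+\frac{B_i}2\Big)\leq\mu+N!\sum_i\big((N+1)L_i+B_i\big)+o(\mu\delta).
\]
The terms in $L_i$ cancel, and there remains
\[
D\geq\frac n2\,N!\sum_iB_i-o(\mu\delta).
\]
By \eqref{eq:DP} and \eqref{eq:B},
\[
\liminf\frac{D}{\mu\lct(J)}\geq\frac n2\big((1-2\sigma)^N-2N!\,C\sigma\big).
\]
The constant $C$ does not depend on $\sigma$, so we conclude by letting $\sigma\to0$.
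\end{proof}

\subsection{Proof of Theorem A} Along any sequence as in Theorem \ref{thm:lct}, inequality \eqref{eq:DP} gives
\begin{equation}\label{eq:final}
\frac{D}{\mu^{n/(n+1)}}\geq\Big(\frac n2-o(1)\Big)(\kappa^{-1}+n\kappa^{1/n})\geq\binom{n+1}2-o(1).
\end{equation}
If the first assertion failed for some $\varepsilon>0$, there would be a sequence with $\mu\to\infty$ and $0<D<(\binom{n+1}2-\varepsilon)\mu^{n/(n+1)}$, contradicting \eqref{eq:final}. The constant is optimal by \eqref{eq:homogeneous}.

Finally, suppose that $D\sim\binom{n+1}2\mu^{n/(n+1)}$. Then \eqref{eq:final} forces $\kappa^{-1}+n\kappa^{1/n}\to n+1$. This function of $\kappa>0$ tends to infinity at both ends and attains its minimum $n+1$ only at $\kappa=1$. Hence $\kappa\to1$, that is, $d\sim\mu^{1/(n+1)}$. \qed

\end{document}
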